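\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\G{\Gamma}\def\CO{\mathcal O}\def\CM{\mathcal M}\def\CE{\mathcal E}
\def\CR{\mathcal R}\def\CH{\mathcal H}\def\CD{\mathcal D}\def\CA{\mathcal A}
\def\fa{\mathfrak a}\def\eps{\varepsilon}\def\vp{\varphi}
\def\Wr{\operatorname{Wr}}\def\Sym{\operatorname{Sym}}

\title[Finiteness of Atkin--Swinnerton-Dyer relations]{On the finiteness of Atkin--Swinnerton-Dyer congruence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be any subgroup of finite index in $SL_2(\Z)$. We prove that a cusp form of sufficiently large weight $k$ for $\G$ which satisfies a three-term Atkin--Swinnerton-Dyer relation at one fixed good prime is a congruence form. We also prove that, for a good prime $\ell$, every nonzero subrepresentation of the noncongruence part of Scholl's $\ell$-adic representation, over any number field, has dimension $\gg\log k$. Consequently only finitely many newforms, of all weights and levels together, satisfy the Atkin--Swinnerton-Dyer relations outside a fixed integer with noncongruence forms for $\G$.
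\end{abstract}
\maketitle

\section{Introduction}

A normalized newform $g=\sum b_nq^n$ of weight $k\ge2$, level $N_g$ and character $\chi$ satisfies
\[
b_{np}-b_pb_n+\chi(p)p^{k-1}b_{n/p}=0\qquad(p\nmid N_g),
\]
and it has two-dimensional Galois representations attached to it. Both facts rest on the Hecke operators. For a noncongruence subgroup these operators yield nothing new \cite{Ber}. Nevertheless Atkin and Swinnerton-Dyer \cite{ASD} found noncongruence cusp forms for which the recursion survives as a congruence.

Let $\G\subset SL_2(\Z)$ have finite index, and let $\mu$ be the least positive integer with $\left(\begin{smallmatrix}1&\mu\\0&1\end{smallmatrix}\right)\in\G$. Write $S_k(\G,\C_p)$ for the $\C_p$-span of the weight $k$ cusp forms with algebraic coefficients, and $\CO$ for the ring of integers of $\C_p$.

\begin{defn}
A form $f=\sum a_nq^{n/\mu}\in S_k(\G,\C_p)$ satisfies a \emph{three-term relation at $p$} if there are $A\in\CO$ and $\lambda\in\CO^\times$ such that the numbers
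\begin{equation}\label{asd}
(a_{np}-Aa_n+\lambda p^{k-1}a_{n/p})/(np)^{k-1},\qquad n\ge1,
\end{equation}
are bounded in $\C_p$. A form $f$ with algebraic coefficients and a newform $g$ of the same weight satisfy the \emph{Atkin--Swinnerton-Dyer relation outside $M$} if, for every $p\nmid MN_g$, the numbers \eqref{asd} with $A=b_p$ and $\lambda=\chi(p)$ are integral at all places above $p$.
\end{defn}

The second notion is that of Li, Long and Yang \cite[Definition 1.1]{LLY}. The first is weaker than the congruence in \cite[Conjecture 1.1]{LLY}.

Scholl \cite{Sch85} attached to $S_k(\G)$ an $\ell$-adic representation $W_{k,\ell}(\G)$, of dimension $2\dim S_k(\G)$, of an open subgroup of $G_\Q=\operatorname{Gal}(\bar\Q/\Q)$. He proved congruences with $2\dim S_k(\G)+1$ terms. We take coefficients in $\bar\Q_\ell$, and denote by $W^{\rm prim}_{k,\ell}(\G)$ the kernel of the trace to the smallest congruence subgroup containing $\G$. This is the noncongruence part of the representation.

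In a number of cases this part comes from congruence forms after all. Scholl \cite{Sch88} gave an example in weight 4. Li, Long and Yang \cite{LLY} found a two-dimensional space of weight 3 whose representation is the sum of those of two newforms, with a basis paired with these newforms by the Atkin--Swinnerton-Dyer relation. Further examples, all of small weight, appear in \cite{ALL,Long,FHLRV,ALLL,LLL}; see the survey \cite{LL}. In each of them the representation breaks up over some number field into pieces of dimension at most two. In the other direction, Kibelbek \cite{Kib} found a space of weight 2 with no three-term basis at half of the primes. Scholl \cite{Sch06} proved that $W^{\rm prim}_{k,\ell}(\G)$ has open symplectic image in even weights for three groups, of index 7, 7 and 9, by using their explicit bad reduction.

These results concern particular groups, and they leave open how far the phenomenon of \cite{LLY} extends. We show that for \emph{every} group it is confined to finitely many weights. Let $n_\G$ be the index of the largest subgroup of $\G$ that is normal in $SL_2(\Z)$. Call a prime \emph{good} if it does not divide $6n_\G$.

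\begin{theorem}\label{A}
Let $p$ be a good prime. There is $k_0=k_0(\G,p)$ such that, for $k\ge k_0$, every $f\in S_k(\G,\C_p)$ satisfying a three-term relation at $p$ is a form for a congruence subgroup.
\end{theorem}

\begin{theorem}\label{B}
Let $\ell$ be a good prime. There are $c>0$ and $k_0$, depending only on $\G$ and $\ell$, with the following property. For $k\ge k_0$, every nonzero subspace of $W^{\rm prim}_{k,\ell}(\G)$ stable under some open subgroup of $G_\Q$ has dimension at least $c\log k$. The same holds for nonzero quotients.
\end{theorem}

Thus in large weight no Hecke character, no elliptic or Hilbert newform, and no other representation of bounded dimension occurs as a subrepresentation or quotient, over any number field. The ranks of \emph{all} nonzero direct factors over $\bar\Q$ of the noncongruence part of Scholl's motive tend to infinity with $k$.

\begin{theorem}\label{C}
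Fix $\G$ and $M\ge1$. Only finitely many newforms, of all weights $k\ge2$ and all levels, satisfy the Atkin--Swinnerton-Dyer relation outside $M$ with a cusp form for $\G$ that is not a congruence form.
\end{theorem}

We do not prove that $W^{\rm prim}_{k,\ell}(\G)$ is semisimple. This is expected, and it would extend Theorem \ref{B} to all composition factors. None of our theorems assumes it. Theorem \ref{A} concerns a fixed prime and a large weight; it says nothing about large primes in a fixed weight.

Here is an outline of the proof. In \S2 and \S3 we replace the modular curve of $\G$ by an \'etale Galois cover $X$ of a congruence curve. On the supersingular residue discs of $X$ there is still a Hecke operator, $T=U+p^{k-1}V\fa$. Here $\fa$ is given on each disc by an automorphism of $X$ which depends on the disc. A theorem of Ihara says that these automorphisms differ as much as possible. We deduce in \S5 that, for an overconvergent form $h$ of trace zero and slow growth, $\fa h$ cannot be very close to an overconvergent form. A three-term relation, or a small subrepresentation, produces an $h$ for which it is (\S7, \S8). The growth of $h$ is controlled by a formula for Eichler integrals in the Gross--Hopkins coordinate (\S4) and by a Wronskian estimate for approximate eigenforms of $T$ (\S6). Theorem \ref{C} is derived in \S9.

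\section{The curve $X$ and its $\ell$-adic representations}

Let $\G_1$ be the largest subgroup of $\G$ normal in $SL_2(\Z)$. Let $N$ be three times the order of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ modulo $\G_1$. Let $B$ be the complete modular curve of $\G(N)$, with the model over $\Z[1/N]$ classifying $(E,\alpha)$, where $\alpha:\Z/N\times\mu_N\cong E[N]$ has determinant one. The cusp $\infty$ is rational, with parameter $t=q^{1/N}$.

The curve of $\G_1\cap\G(N)$ is a Galois cover of $B_\C$, unramified even at the cusps. Let $G_0$ be its group. Let $X\to B$ be the cover defined by the intersection of the kernels of all homomorphisms $\pi_1(B(\C))\to G_0$, and let $G$ be its group. Then $X$ is the modular curve of a subgroup $\G'\subset\G$ normal in $SL_2(\Z)$, and no good prime divides $N|G|$.

Since the cover is characteristic, it has a model over $\Q$ with a rational point $\infty$ above $\infty$. For good $p$, Grothendieck's specialization theorem extends it to a finite \'etale cover of $B_{\Z_p}$ with geometrically connected fibres. We pull back to $X$ the universal elliptic curve and the Hodge bundle $\omega$.

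Let $j:X^\circ\hookrightarrow X$ be the complement of the cusps, and let $\mathcal F_\ell$ be the relative $H^1$ of the elliptic curve. Put
\[
w=k-1,\qquad W_{k,\ell}=H^1(X_{\bar\Q},j_*\Sym^{k-2}\mathcal F_\ell)\otimes\bar\Q_\ell .
\]
By \cite{Sch90,Sch96}, this representation of $G_\Q$ is cut out by an algebraic projector from the cohomology of a Kuga--Sato variety. That variety is an \'etale cover of the one over $B$, so it has good reduction at good primes. For good $p\ne\ell$ the characteristic polynomial $H_p(Z)$ of geometric Frobenius lies in $\Z[Z]$ and is independent of $\ell$. Its roots have absolute value $p^{w/2}$.

A superscript $0$ denotes the kernel of the trace $\sum_{\gamma\in G}\gamma^*$. The space $W^0_{k,\ell}$ is stable under $G_\Q$. It contains $W^{\rm prim}_{k,\ell}(\G)$, because $\G\cdot\G(N)$ is a congruence subgroup containing $\G$. The next two lemmas use standard arguments.

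\begin{lemma}\label{unit}
For good $p$, let $P_k\in\CO[Z]$ be the monic factor of $H_p$ whose roots are the $p$-adic unit roots of $H_p$. Its degree is bounded independently of $k$.
\end{lemma}

\begin{proof}
Let $k\ge3$. The reciprocal polynomial of $H_p$ divides the $L$-function of $\Sym^{k-2}\mathcal F_\ell$ on $X^\circ_{\F_p}$, which is a polynomial with integer coefficients. Modulo $p$ this $L$-function is $\prod_x(1-a_x^{k-2}Z^{\deg x})^{-1}$, where $a_x\in\Z$ is the trace of Frobenius of the fibre at the closed point $x$. This depends only on $k$ modulo $p-1$.
\end{proof}

\begin{lemma}\label{conn}
There is a number field $K_0$, independent of $k$ and $\ell$, such that every subspace of $W_{k,\ell}$ stable under an open subgroup of $G_\Q$ is stable under $G_{K_0}$.
\end{lemma}

\begin{proof}
Modulo $\ell$, the sheaf $\Sym^{k-2}\mathcal F_\ell$ is a successive extension of sheaves attached to the finitely many simple $\F_\ell[GL_2(\F_\ell)]$-modules. So the composition factors of the reduction of $W_{k,\ell}$ lie in a finite set independent of $k$. Choose $K_0$, Galois over $\Q$, which trivializes them for $\ell=2$ and $\ell=3$.

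If a good prime $p$ splits completely in $K_0$, the roots of $H_p$ are $1$ modulo all primes above $2$ and $3$. They therefore generate a torsion-free group. Hence, for any $\ell\neq p$, the Frobenius at $p$ generates a subgroup of $GL(W_{k,\ell})$ with connected Zariski closure. By Chebotarev's theorem, $G_{K_0}$ maps into the identity component of the Zariski closure of the image of $G_\Q$. This component preserves every subspace stable under an open subgroup.
\end{proof}

\section{Overconvergent forms and the supersingular discs}

Fix a good prime $p$, so that $p\ge5$, and work over $\C_p$ with $|p|=p^{-1}$. Logarithms are taken to base $p$, and implied constants depend only on $\G$ and $p$. Put
\[
r=\frac1{p+1},\qquad J=\frac k{p-1},\qquad J'=\frac{k-2}{p-1}.
\]
Thus $r+pr=1$ and $J\le k/4$. Let $S_k$ be the space of cusp forms on $X$ over $\C_p$. Let $\sigma$ be the Frobenius endomorphism of $X_{\F_p}$, let $\Sigma\subset X(\bar\F_p)$ be the set of supersingular points, and put $s=|\Sigma|=(p-1)\deg\omega$.

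For $x\in\Sigma$, the residue disc $D_x$ is the deformation space of the elliptic curve $E_x$. Choose an integral coordinate $u$ on it over $W(\bar\F_p)$, and an integral generator of $\omega$. For rational $0<v<1$, the \emph{circle $v$} is the set $|u|=p^{-v}$. On it the Hasse invariant has valuation $v$. We use the following spaces of sections of $\omega^\kappa$.
\begin{itemize}
\item $\CM_\kappa(v)$ consists of the sections on the part of $X$ where the Hasse invariant has valuation at most $v$. The union $\CM_\kappa$ over $v>0$ is the space of overconvergent forms.
\item $\CR_\kappa(v)$ consists of the sections on the union of the annuli $p^{-v}\le|u|<1$.
\item $\CE_\kappa$ consists of the sections on the union of the discs $D_x$.
\end{itemize}
We write $y\equiv y'$ if, near the boundary of the discs, $y-y'$ is the restriction of an element of $\CE_\kappa$.

Let $|y|_{x,v}$ be the supremum of $|y|$ on the circle $v$ of $D_x$, and put
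\[
\|y\|_v=p^{\kappa v/(p-1)}\max_x|y|_{x,v},\qquad\|y\|_0=\lim_{v\to0}\|y\|_v .
\]
The function $\log\|y\|_v$ is convex in $v$. By the maximum principle,
\begin{equation}\label{growth}
\|g\|_v\le p^{J(v-v')}\|g\|_{v'}\qquad(g\in\CE_k,\ 0\le v'\le v).
\end{equation}
The special fibre of $X$ is irreducible. So for $h\in\CM_\kappa$, the number $\|h\|_0$ is the supremum of $|h|$ on the ordinary locus, and also the largest absolute value of a coefficient of the $t$-expansion. In weight $2-k$ we write $y=\sum_{i\in\Z}c_{x,i}(y)u^{-i}$ on the annulus at $x$, so that
\begin{equation}\label{coef}
\|y\|_v=\max_{x,i}|c_{x,i}(y)|\,p^{(i-J')v}.
\end{equation}

\begin{lemma}\label{global}
{\rm(a)} For $h\in\CM_\kappa$, the norm $\|h\|_v$ is nondecreasing in $v$.

{\rm(b)} Let $k\ge3$ and $h\in\CM_{2-k}$. Suppose that $h\equiv\sum_jy_j$, a finite sum with $y_j\in\CR_{2-k}(v_j)$ and $v_j\ge v$. Then $h\in\CM_{2-k}(v)$ and $\|h\|_v\le\max_j\|y_j\|_{v_j}$.
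\end{lemma}

\begin{proof}
Assume $\|h\|_0=1$. The reduction of $h$ is a nonzero section of a bundle of degree $s\kappa/(p-1)$, with no poles outside $\Sigma$. It therefore has order at most $\kappa/(p-1)$ at some point of $\Sigma$. Hence $\|h\|_v\ge1$, and convexity gives (a).

In (b), $h$ extends by gluing. In \eqref{coef} for $h$, the terms with $i<J'$ are at most $1$, and we have just seen that some term with $i\ge J'$ is at least $1$. So the maximum is attained with $i\ge J'>0$. For such $i$ we have $c_{x,i}(h)=\sum_jc_{x,i}(y_j)$ and $(i-J')v\le(i-J')v_j$.
\end{proof}

We next recall the canonical subgroup \cite{Katz,Buz}. Division by it defines a lifting of Frobenius near the ordinary locus of $B$. Since $X\to B$ is \'etale, this lifts uniquely to a lifting $\Psi$ of $\sigma$, and $\Psi$ is $t\mapsto t^p$ at $\infty$. The usual operators $V$ and $U$ on $\CM_\kappa$ are defined by pullback and trace along $\Psi$. They act by
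\[
V\sum a_nt^n=\sum a_nt^{np},\qquad U\sum a_nt^n=\sum a_{np}t^n,
\]
and commute with the trace over $G$. For small $v$, the operator $U$ is compact on $\CM_\kappa(v)$.

The local picture is the following \cite{DR}. The Frobenius isogeny $E_x\to E_{\sigma x}$ has a universal deformation $\pi:E\to E'$ over $W(\bar\F_p)[[\xi,\xi']]/(\xi\xi'-p)$. Let $\CA_x$ be the generic fibre, the annulus $p^{-1}<|\xi|<1$. The curves $E$ and $E'$ define finite \'etale maps of degree $p+1$ from $\CA_x$ to $D_x$ and $D_{\sigma x}$. Modulo $p$, the coordinates $u,u'$ of these discs are
\begin{equation}\label{kron}
u=\xi\cdot\text{unit}+\xi'^p\cdot\text{unit},\qquad u'=\xi^p\cdot\text{unit}+\xi'\cdot\text{unit}.
\end{equation}
On invariant differentials, $\pi^*$ is $\xi'$ times a unit and the dual $\hat\pi^*$ is $\xi$ times a unit. The part $|\xi|>p^{-pr}$ of $\CA_x$ maps isomorphically onto $|u|>p^{-pr}$, and there $\Psi$ is $u\mapsto u'$. In weight $\kappa$ we have $Vy=p^{-\kappa}\pi^*y$. This defines $Vy$ on the circles $v<pr$ for $y\in\CE_\kappa$, and it gives
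\begin{equation}\label{Viso}
\|Vy\|_v=\|y\|_{pv}\qquad(y\in\CR_\kappa(pv),\ v<r).
\end{equation}
The preimage in $\CA_x$ of a point on the circle $v<pr$ of $D_{\sigma x}$ consists of $p$ points with $|\xi|=p^{-v/p}$ and one point with $|\xi|=p^{v-1}$. At the last point, $\ker\hat\pi$ is the canonical subgroup of $E'$.

Because $E_x$ is supersingular, there is a unique isomorphism $\iota_x:E_x\to E_{\sigma^2x}$ such that $\iota_x\circ[p]$ is the square of Frobenius. It identifies $D_x$ with $D_{\sigma^2x}$, together with their universal curves. For sections on the discs or annuli, define
\[
(\fa y)|_{D_{\sigma^2x}}=(\iota_x^{-1})^*(y|_{D_x}).
\]
The operator $\fa$ preserves all the norms $\|\cdot\|_v$. It commutes with $V$, since $\iota_{\sigma x}=\iota_x^{(p)}$.

For $g\in\CE_k$, define $Tg\in\CE_k$ on $D_{\sigma x}$ as the trace from $\CA_x$ of $p^{-1}\hat\pi^*(g|_{D_x})$. Put $\vp=p^wV$ in weight $k$. The first $p$ points of a fibre contribute $Ug$ to this trace. The last contributes $\vp\fa g$, because the Frobenius of $E_{\sigma x}$ is $\iota_x$ composed with the reduction of $\hat\pi$. Thus near the boundary
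\begin{equation}\label{hecke}
Tg=Ug+\vp\fa g .
\end{equation}

Bol's operator $\theta^w:\omega^{2-k}\to\omega^k$ is an algebraic differential operator of order $w$, equal to $(t\,d/dt)^w$ on $t$-expansions. It commutes with $G$ and $\fa$. It satisfies $\theta^wV=\vp\theta^w$, and $\|\theta^wh\|_0\le\|h\|_0$ for $h\in\CM_{2-k}$. Put
\[
\CH_k=\CM_k/\theta^w\CM_{2-k}.
\]
We use the following known comparison.

\begin{prop}\label{comp}
The representation $W_{k,p}$ is crystalline at $p$. Let $\CD_k$ be its filtered module, with scalars extended to $\C_p$. The Frobenius of $\CD_k$ has characteristic polynomial $H_p$. The filtration jumps only at $0$ and $w$, and $\operatorname{Fil}^w=S_k$. The map $S_k\to\CH_k$ extends to an injection $\CD_k\to\CH_k$ which carries Frobenius to $\vp$. All of this is compatible with the trace over $G$.
\end{prop}

The first assertions come from \cite{Fal,KM} applied to the Kuga--Sato variety. The injection is restriction, in rigid cohomology with coefficients in the symmetric power, to the ordinary locus. The description of the target and its Frobenius by $\theta^w$ and $V$ is in \cite{Col}; it is local on $B$ and pulls back to $X$.

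Since $UV=1$ and $\vp$ is bijective on $\CD_k$, we obtain
\begin{equation}\label{Uinv}
U=p^w\vp^{-1}\ \text{ on }\CD_k,\qquad f-VUf\in\theta^w\CM_{2-k}\ \text{ for }f\in S_k .
\end{equation}

\section{Eichler integrals on the supersingular discs}

Let $e_0,e_1$ be a basis of $H^1_{\rm cris}(E_x/W(\bar\F_p))$ such that $e_0$ reduces into the Hodge line. Regard $e_0,e_1$ as horizontal sections of the relative de Rham cohomology over $D_x$. An integral generator of $\omega$ has the form $\phi_0e_0+\phi_1e_1$.

Gross and Hopkins \cite[\S25]{GH} computed $\phi_0$ and $\phi_1$ for a particular choice of coordinate, generator and basis. The series $\phi_0$ and $\phi_1/u$ have constant term $1$, and each of their monomials with denominator $p^j$ has degree at least $j(p+1)$. So $|\phi_0-1|<1$ and $|\phi_1/u-1|<1$ on the disc $|u|<p^{-r}$. On this disc $z=\phi_1/\phi_0$ is therefore a coordinate, the circle $v$ is $|z|=p^{-v}$ for $r<v<1$, and $e_z=e_0+ze_1$ is a generator of $\omega$ of absolute value one. These three properties hold for every basis as above, since two such bases differ by a matrix that is triangular modulo $p$.

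Under the Kodaira--Spencer isomorphism, $dz$ is a constant unit times $e_z^2$. So Bol's identity reads
\begin{equation}\label{bol}
\theta^w\big(F(z)e_z^{2-k}\big)=c\,F^{(w)}(z)e_z^k,\qquad c\in\CO^\times .
\end{equation}
The horizontal sections of the $(k-2)$nd symmetric power give $w$ independent solutions of $\theta^wy=0$ on all of $D_x$. It follows that $\theta^w:\CE_{2-k}\to\CE_k$ is onto, by variation of constants. It also follows that, on the annuli,
\begin{equation}\label{ker}
\theta^wy=\theta^wy'\quad\Longrightarrow\quad y\equiv y'.
\end{equation}

From here to the end of \S8, except in Lemma \ref{bounded}, the weight $k$ is assumed large. Put
\[
\eps=kp^{2-w}.
\]

\begin{prop}\label{eichler}
There is a linear map $I:\CE_k\to\CE_{2-k}$ with $\theta^wIg=g$ such that, for $r<v\le pr-1/k$:
\begin{itemize}
\item[(a)] $\|VIg\|_v\le\eps\|g\|_{1-v-1/k}$;
\item[(b)] $\|y\|_v\ge\eps p^{-3}k^{-2}\|g\|_{1-v}$ for all $y\in\CR_{2-k}(v)$ with $y\equiv VIg$.
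\end{itemize}
\end{prop}

\begin{proof}
Fix $x$ and $e_0,e_1$ as above. The image of $H^1_{\rm cris}(E_{\sigma x})$ under Frobenius is spanned by $e_0$ and $pe_1$, and the kernel of Frobenius modulo $p$ is the Hodge line. So there is a basis $e_0',e_1'$ at $\sigma x$, of the same kind, with $\pi^*e_0'=pe_1$ and $\pi^*e_1'=e_0$. Then $\pi^*(e_0'+z'e_1')=z'e_0+pe_1$. On the circles $r<v<pr$ this gives $z'=p/z$ and
\[
V\big(F(z')e_{z'}^\kappa\big)=F(p/z)\,z^{-\kappa}e_z^\kappa .
\]
Write $g=\sum_{i\ge0}g_iz'^ie_{z'}^k$ near the centre of $D_{\sigma x}$. Let $Ig$ be the solution of $\theta^wIg=g$ on $D_{\sigma x}$ which vanishes to order $w$ at $z'=0$. By \eqref{bol},
\begin{equation}\label{formula}
VIg=c^{-1}\sum_{i\ge0}\frac{i!\,p^{w+i}}{(w+i)!}\,g_i\,z^{-1-i}\,e_z^{2-k}.
\end{equation}
We have $(w+i)!/i!=w!\binom{w+i}i$, so the usual estimates for factorials and binomial coefficients give
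\[
\frac{p^{w/(p-1)}}{pw}\le\Big|\frac{i!}{(w+i)!}\Big|\le(w+i)\,p^{w/(p-1)}.
\]
Put $v'=1-v-1/k\ge r$. Then $|g_i|\le p^{(i-J)v'}\|g\|_{v'}$, and $(w+i)p^{-i/k}\le k$. Hence
\[
\|VIg\|_v\le k\,p^{-w+v+w/(p-1)-Jv'-J'v}\|g\|_{v'}=k\,p^{-w+v(p+1)/(p-1)}\|g\|_{v'},
\]
which gives (a).

The series \eqref{formula} contains only negative powers of $z$. Adding an element of $\CE_{2-k}$ therefore cannot decrease its norm. Hence
\[
\|y\|_v\ge(pw)^{-1}p^{-w+((p+1)v-1)/(p-1)}\|g\|_{1-v}\ge(pk)^{-1}p^{-w}\|g\|_{1-v},
\]
which is (b).
\end{proof}

Now put
\[
m=\lfloor\tfrac14\log k\rfloor,\qquad v_0=p^{-m-2}\ge p^{-2}k^{-1/4}.
\]
In weight $2-k$, write $y\prec\beta$ if $y\equiv\sum y_j$, a finite sum with $y_j\in\CR_{2-k}(v_j)$, $v_j\ge v_0$ and $\|y_j\|_{v_j}\le\beta$. By Lemma \ref{global},
\begin{equation}\label{prec1}
h\in\CM_{2-k},\ h\prec\beta\quad\Longrightarrow\quad\|h\|_0\le\|h\|_{v_0}\le\beta .
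\end{equation}
Apply Proposition \ref{eichler}(a) with $v=pr-1/k$, and then \eqref{Viso} repeatedly. Since $Ig\equiv0$, we get
\begin{equation}\label{prec2}
R(V)Ig\prec\eps\|g\|_r\qquad(g\in\CE_k,\ R\in\CO[Z],\ \deg R\le m+2).
\end{equation}

\section{A consequence of Ihara's theorem}

Let $\langle p\rangle$ be the automorphism $(E,\alpha)\mapsto(E,\alpha\circ\operatorname{diag}(p,p^{-1}))$ of $B$. At a supersingular point one has $\alpha^{(p^2)}=\iota_x\circ\alpha\circ\operatorname{diag}(p,p^{-1})$. So on $B$ all the maps $\iota_x$ are restrictions of $\langle p\rangle$. Let $B'$ be the model of $B_{\bar\F_p}$ over $\F_{p^2}$ whose Frobenius endomorphism is $\langle p\rangle^{-1}\sigma^2$. All its supersingular points are rational.

\begin{theorem}[Ihara \cite{Iha}]
The curve $B'$ has no nontrivial connected finite \'etale cover in which all supersingular points split completely.
\end{theorem}

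Since $\G'$ is normal in $SL_2(\Z)$, the automorphism $\langle p\rangle$ lifts to an automorphism $\tau$ of $X$ over $\CO$. For each $x\in\Sigma$ there is a unique $\gamma_x\in G$ with $\iota_x=\tau\gamma_x$ on $D_x$. We choose $\tau$ so that $\gamma_{x_0}=1$ for some $x_0$.

\begin{lemma}\label{gen}
The elements $\gamma_x$ generate $G$.
\end{lemma}

\begin{proof}
Let $G_1$ be the subgroup they generate. The map $\Phi=\tau^{-1}\sigma^2$ is the Frobenius endomorphism of a model of $X_{\bar\F_p}$ covering $B'$, and $\Phi(x)=\gamma_xx$ for $x\in\Sigma$. Define an automorphism $\psi$ of $G$ by $\Phi\gamma=\psi(\gamma)\Phi$. Then
\[
\gamma_{\gamma x}=\psi(\gamma)\gamma_x\gamma^{-1}.
\]
Taking $x=x_0$ shows that $\psi(\gamma)\gamma^{-1}\in G_1$ for all $\gamma$. Hence $G_1$ is normal and stable under $\psi$. So $\Phi$ descends to $X/G_1$, where it fixes every supersingular point. Ihara's theorem gives $G_1=G$.
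\end{proof}

\begin{prop}\label{rigid}
Let $h\in\CM^0_{2-k}$, $h'\in\CM_{2-k}$ and $0<\eta<J'$. Suppose that
\[
h\prec\beta,\qquad\fa h-h'\prec\beta p^{-2\eta}.
\]
Then $\|h\|_0$ and $\|h'\|_0$ are at most $\beta'=\beta p^{-\eta v_0/s}$.
\end{prop}

\begin{proof}
By \eqref{prec1}, $\|h\|_{v_0}\le\beta$. Hence $h'\prec\beta$, and $\|h'\|_{v_0}\le\beta$. Fix $x\in\Sigma$, and consider the overconvergent form
\[
h_x=\big((\tau\gamma_x)^{-1}\big)^*h-h'.
\]
We have $\|h_x\|_{v_0}\le\beta$. On the annulus at $\sigma^2x$ the form $h_x$ equals $\fa h-h'$. So by \eqref{coef},
\[
|c_{\sigma^2x,i}(h_x)|\le\beta p^{-\eta}\qquad(i\ge J'-\eta).
\]

We claim that $\|h_x\|_0\le\beta'$. We may suppose $\|h_x\|_0>\beta p^{-\eta}$. Scale $h_x$ to norm one and reduce it. The reduction has pole order less than $J'-\eta$ at $\sigma^2x$. Its pole orders at the $s$ points of $\Sigma$ add up to at least $sJ'$. So one of them is at least $J'+\eta/s$. By \eqref{coef}, $\beta\ge\|h_x\|_0\,p^{\eta v_0/s}$, as claimed.

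Comparing $h_x$ with $h_{x_0}$ gives $\|\gamma_x^*h-h\|_0\le\beta'$. By Lemma \ref{gen}, $\|\gamma^*h-h\|_0\le\beta'$ for every $\gamma\in G$. Sum over $G$. Since $h$ has trace zero and $p\nmid|G|$, we get $\|h\|_0\le\beta'$. The bound for $h'$ follows from that for $h_x$.
\end{proof}

\section{The growth of an approximate eigenform}

For a general cusp form, the ratio $\|f\|_r/\|f\|_0$ can be exponentially large in $k$. This does not happen for approximate eigenforms of $T$, however small the eigenvalue is.

\begin{prop}\label{flat}
Let $0\ne f\in S_k$ and $a\in\C_p$ satisfy $\|Tf-af\|_0\le p^{-J}\|f\|_0$. Then
\[
\log\big(\|f\|_r/\|f\|_0\big)=O\big(\sqrt{k\log k}\big).
\]
\end{prop}

We compare the sizes of a Wronskian on two circles, as in Cartan's proof of the second main theorem of value distribution theory. The lower bound needed is a form of the estimate of Dwork and Robba \cite{DwR}.

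\begin{lemma}\label{wr}
Let $y_1,\dots,y_n\in\CO[[\zeta]]$ and $b\ge1$. Suppose that every nontrivial $\bar\F_p$-linear combination of their reductions is nonzero and vanishes to order at most $b$ at $0$. Then the Wronskian has Gauss norm $|\Wr(y_1,\dots,y_n)|\ge b^{-n(n-1)/2}$.
\end{lemma}

\begin{proof}
Extend the Gauss norm multiplicatively to the fraction field. The operators $\partial^{[e]}=\frac1{e!}(d/d\zeta)^e$ do not increase it. Let $\Delta(y_1,\dots,y_n)$ be the maximum of $|\det(\partial^{[e_j]}y_i)|$ over $0\le e_1,\dots,e_n\le b$. The hypothesis says that $\Delta=1$.

We show by induction on $n$ that $\Delta\le b^{n(n-1)/2}|\Wr|$ for all tuples in the fraction field. By Leibniz's rule, multiplying all the $y_i$ by $y\ne0$ multiplies both sides by $|y|^n$. So we may assume $y_1=1$, and then $\Wr=\Wr(y_2',\dots,y_n')$. For $1\le e\le b$ we have $\partial^{[e]}y=e^{-1}\partial^{[e-1]}y'$ and $|e^{-1}|\le b$. Hence $\Delta(1,y_2,\dots,y_n)\le b^{n-1}\Delta(y_2',\dots,y_n')$.
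\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Normalize $\|f\|_r=1$, and let $x$ be a point at which this norm is attained. Put
\[
L(v)=\log\|f\|_v,\qquad L_T(v)=Jv+\log|Tf|_{\sigma x,v},
\]
allowing $L_T=-\infty$. Both functions are convex. The function $L$ is nondecreasing, has slopes at most $J$, and vanishes at $r$.

On $\CA_x$ put $Y=p^{-1}\hat\pi^*f$, so that $Tf$ is the trace of $Y$. On the circle $|\xi|=p^{-\nu}$ with $\nu<pr$ we have $|Y|=p|\xi|^k|f|$. Since $k+J=pJ$,
\begin{equation}\label{Ysize}
\log|Y|\le1+L(\nu)-pJ\nu ,
\end{equation}
with equality for the supremum when $\nu=r$.

The bound \eqref{Ysize} holds on every annulus, so $\|Tf\|_{pr}\le p$. By \eqref{growth}, $\|Tf-af\|_v\le p^{J(v-1)}$. Hence $\log|a|+L(pr)\le1$. Also $0\le L(\frac12)\le\min(L(pr),J)/2$ and $L_T(\frac12)\le\max(\log|a|+L(\frac12),-J/2)$. Therefore
\begin{equation}\label{mid}
L_T(\tfrac12)\le L_T(\tfrac12)+L(\tfrac12)\le1 .
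\end{equation}

Let $Y_0,\dots,Y_p$ be the branches of $Y$ over $D_{\sigma x}$, and put $Y_i^*=Y_i-Tf/(p+1)$, so that $\sum Y_i^*=0$. Trivialize $\omega$, differentiate with respect to $u'$, and set
\[
\Omega_0=\Wr(Y_1^*,\dots,Y_p^*),\qquad\Omega_1=\Wr(Tf,Y_1^*,\dots,Y_p^*).
\]
A permutation of the $p+1$ branches changes these only by sign. So $\Omega_0^2$ and $\Omega_1^2$ are analytic on $D_{\sigma x}$. Put $K=\lceil\sqrt{k\log k}\,\rceil$.

\smallskip
\emph{Step 1: lower bounds.} Let $\zeta=u'/p^{pr}$, and let $\bar\xi$ be the reduction of $\xi/p^r$. By \eqref{kron}, the map from the circle $|\xi|=p^{-r}$ to the disc $|\zeta|\le1$ reduces to
\[
\zeta=c_1\bar\xi^{\,p}+c_2\bar\xi^{-1},\qquad c_1c_2\ne0 .
\]
This is \'etale of degree $p+1$ over the affine line. So the cover splits over $|\zeta|<1$. After multiplication by $p^{1-pJr}$, the $Y_i$ lie in $\CO[[\zeta]]$. Their reductions are the conjugates over $\bar\F_p(\zeta)$ of a nonzero polynomial $\bar Y$ in $\bar\xi$. This polynomial is divisible by $\bar\xi^k$, and it has degree $O(k)$ because $f$ has $O(k)$ zeros.

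A nonzero polynomial in $\zeta$ cannot vanish at $\bar\xi=0$. Hence the reductions $\bar Y_i^*$ are nonzero. Their sum is zero, so none of them is Galois invariant.

One point above $\zeta=\infty$ has ramification index $p$. So the Galois group contains a $p$-cycle, which we may suppose fixes the index $0$. It acts on $\bar\F_p^{\,p}$ by the regular representation, in which every nonzero stable subspace contains $(1,\dots,1)$. As $\bar Y_1^*+\dots+\bar Y_p^*=-\bar Y_0^*\ne0$, the functions $\bar Y_1^*,\dots,\bar Y_p^*$ are linearly independent. An element of their span fixed by the $p$-cycle is a multiple of $\bar Y_0^*$. So the span contains no nonzero polynomial in $\zeta$.

Elements of the span have $O(k)$ poles on the Galois closure of the reduced cover, which is a fixed curve. So the nonzero ones vanish to order $O(k)$ at any point. Lemma \ref{wr} gives
\begin{equation}\label{low0}
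\log\sup_{|\zeta|<1}|\Omega_0|\ge-p^2Jr-O(\log k).
\end{equation}
Suppose also that $L_T(pr)\ge-K$. By \eqref{mid} and the Newton polygon, $Tf$ then has $O(k)$ zeros in $|\zeta|\le1$. Scaled to norm one on that disc, it reduces to a nonzero polynomial in $\zeta$ of degree $O(k)$. Lemma \ref{wr} applies again, and since $(p+1)pr=p$ it gives
\begin{equation}\label{low1}
\log\sup_{|\zeta|<1}|\Omega_1|\ge L_T(pr)-pJ-O(\log k).
\end{equation}

\emph{Step 2: upper bounds.} Take a point on the circle $v$ of $D_{\sigma x}$, where $\frac12\le v<pr$. Number the branches there so that $Y_0$ has $\nu=1-v$ and the others have $\nu=v/p$. The derivation $d/du'$ has norm $O(1)$ on all these circles of $\CA_x$. So by \eqref{Ysize}, the derivatives of order at most $p$ of $Y_0$, of $Y_i$ with $i\ge1$, and of $Tf$ have logarithmic sizes at most
\[
L(1-v)-pJ(1-v),\qquad L(v/p)-Jv,\qquad L_T(v)-Jv,
\]
respectively, up to $O(1)$. Up to nonzero constants depending only on $p$,
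\[
\Omega_1=\Wr(Tf,Y_0,\dots,Y_{p-1}),\qquad\Omega_0=\Wr(Y_0^*,Y_1-Y_p,\dots,Y_{p-1}-Y_p).
\]
We now compare with Step 1 by the maximum principle. If $L_T(pr)\ge-K$, then \eqref{low1} gives
\begin{equation}\label{ineq1}
L_T(v)+L(1-v)+(p-1)L(v/p)\ge L_T(pr)-O(\log k).
\end{equation}
In all cases, writing $v=pr-\delta$, the bound \eqref{low0} gives
\begin{equation}\label{ineq0}
\max\big(L(r+\delta)-J\delta,\ L_T(v)+pJ\delta\big)+(p-1)L(r-\delta/p)\ge-O(\log k).
\end{equation}

\emph{Step 3: conclusion.} Suppose $L_T(pr)\ge-K$. Take $v=\frac12$ in \eqref{ineq1} and use \eqref{mid}. We get $L(1/(2p))\ge-O(K)$. Since $1/(2p)<r$ and $L(r)=0$, convexity gives $L(0)\ge-O(K)$.

Suppose $L_T(pr)<-K$, and take $\delta=K/(3k)$. For large $k$, convexity and \eqref{mid} give $L_T(pr-\delta)\le(1-K)/2$. Also $pJ\delta\le K/2$ and $L(r+\delta)\le J\delta$. So the maximum in \eqref{ineq0} is at most $1$, and $L(r-\delta/p)\ge-O(\log k)$. Convexity gives $L(0)\ge-O(\delta^{-1}\log k)=-O(K)$.
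\end{proof}

\section{The three-term congruence relations}

\begin{prop}\label{key}
For large $k$ there is no nonzero $f\in S_k^0$ with both of the following properties:
\begin{itemize}
\item[(i)] $Q(\vp)f=0$ in $\CH_k$ for some monic $Q\in\CO[Z]$ of degree at most $m$;
\item[(ii)] $\|Tf-af\|_0\le p^{-J}\|f\|_0$ for some $a\in\C_p$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose $f$ exists. Normalize $\|f\|_r=1$ and put $g=Tf-af$. By \eqref{hecke} and (ii), $\|Uf-af\|_0<\|f\|_0$. Hence $|a|\le1$. As $f$ has no constant term, the first coefficient of maximal absolute value shows that $\|f-aVf\|_0=\|f\|_0$. So $\|f-VUf\|_0=\|f\|_0$.

By \eqref{Uinv} there is $h_1\in\CM_{2-k}$ with $\theta^wh_1=f-VUf$. Replacing $h_1$ by $(1-VU)h_1$, we may assume that its expansion involves only exponents prime to $p$. The series $V^jh_1$ then have disjoint supports, so
\begin{equation}\label{h1}
\|Q(V)h_1\|_0=\|h_1\|_0\ge\|f\|_0 .
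\end{equation}
By (i) there is $h_Q\in\CM^0_{2-k}$ with $\theta^wh_Q=Q(\vp)f$. Put
\[
h=V^2h_Q,\qquad h'=p^wQ(V)h_1-p^wh_Q+aVh_Q .
\]
Using \eqref{hecke}, we find on the annuli
\[
\theta^wh'=\vp Q(\vp)(af-Uf)=\vp Q(\vp)(\vp\fa f-g)=\theta^w\fa h-\vp Q(\vp)g .
\]
So \eqref{ker}, \eqref{prec2} and \eqref{growth} give
\[
h\equiv V^2Q(V)If\prec\eps,\qquad\fa h-h'\equiv VQ(V)Ig\prec\eps p^{-J(1-r)}.
\]

Proposition \ref{rigid} applies with $\beta=\eps$ and $\eta=J/3$. It bounds $\|h_Q\|_0=\|h\|_0$ and $\|h'\|_0$ by $\eps p^{-\eta v_0/s}$. By the definition of $h'$ and \eqref{h1},
\[
\|f\|_0\le p^w\eps\,p^{-\eta v_0/s}=kp^2\,p^{-\eta v_0/s}.
\]
Since $\eta v_0\gg k^{3/4}$, this contradicts Proposition \ref{flat}.
\end{proof}

The next lemma passes from a condition at one cusp to cohomology. It holds for all $k\ge2$.

\begin{lemma}\label{bounded}
Let $y=\sum_{n\ge1}c_nt^n\in\CM_k$ have its class in $\CD_k$, and suppose that the numbers $c_n/n^w$ are bounded. Then $P_k(\vp)y=0$ in $\CH_k$.
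\end{lemma}

\begin{proof}
The series $F=\sum c_nn^{-w}t^n$ has bounded coefficients. Since $H_p(\vp)y=0$ in $\CH_k$, we have $H_p(V)F\in\CM_{2-k}+\C_p$. We need $P_k(V)F\in\CM_{2-k}+\C_p$. So it suffices to prove the following: if $F_1$ is a bounded series, $|\alpha|<1$, and $(V-\alpha)F_1\in\CM_{2-k}+\C_p$, then $F_1\in\CM_{2-k}+\C_p$.

Applying $U$ gives $(1-\alpha U)F_1\in\CM_{2-k}(v)+\C_p$ for some small $v$. The operator $1-\alpha U$ is injective on bounded series. It is bijective on the constants, and also on $\CM_{2-k}(v)$ because $U$ is compact there. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $f$ satisfy a three-term relation with constants $A$ and $\lambda$, and put $y=(U-A+\lambda\vp)f$. Since $N/\mu$ is an integer prime to $p$, Lemma \ref{bounded} applies to $y$. So
\begin{equation}\label{rel}
P_k(\vp)y=\theta^wh\qquad\text{for some }h\in\CM_{2-k}.
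\end{equation}
Apply the projector $1-|G|^{-1}\sum\gamma^*$ to $f$, $y$ and $h$. It now suffices to show that \eqref{rel}, with $f\in S^0_k$, forces $f=0$; for then the original form is a form for $\G(N)$.

By \eqref{Uinv}, property (i) of Proposition \ref{key} holds with
\[
Q=P_k\cdot(Z^2-\lambda^{-1}AZ+\lambda^{-1}p^w).
\]
By Lemma \ref{unit}, this has degree at most $m$ for large $k$.

On the annuli, $y=g_1+\vp g_2$ with $g_1=Tf-Af$ and $g_2=(\lambda-\fa)f$. Both lie in $\CE_k$, and $\|g_i\|_0\le\|f\|_0$. Hence
\[
h\equiv P_k(V)(Ig_1+VIg_2)\prec\eps p^{Jr}\|f\|_0 .
\]
Since $P_k(0)$ is a unit and $\vp$ has norm $p^{-w}$, we get
\[
\|y\|_0=\|P_k(\vp)y\|_0\le\|h\|_0\le\eps p^{Jr}\|f\|_0 .
\]
The same bound holds for $g_1=y-\vp g_2$. For large $k$ we have $\eps p^{Jr}\le p^{-J}$. So (ii) holds too, and $f=0$.
\end{proof}

\section{Subrepresentations of Scholl's representation}

\begin{lemma}\label{iso}
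If $h\in\CM^0_{2-k}$ and $Q\in\CO[Z]$ is monic, then $\|Q(V)h\|_0=\|h\|_0$.
\end{lemma}

\begin{proof}
Let $\|h\|_0=1$, and suppose that the reduction $\bar h$ has constant $t$-expansion. Then $\bar h^{p-1}$ is a constant times the $(2-k)$th power of the Hasse invariant. The Hasse invariant has simple zeros, so $p-1$ divides $k-2$, and $\bar h$ is itself a constant times a power of it. Thus $\bar h$ is $G$-invariant. This is impossible, as $\bar h$ has trace zero and $p\nmid|G|$.

So $\bar h$ has a nonconstant term, say of least exponent $n$. If $Z^j$ is the lowest power occurring in the reduction $\bar Q$, then $t^{np^j}$ occurs in $\bar Q(V)\bar h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $p=\ell$. By Poincar\'e duality, $W^{\rm prim}_{k,p}(\G)$ is self-dual up to twist, so it is enough to treat subspaces. By Lemma \ref{conn}, a subspace as in the theorem has at most $[K_0:\Q]$ conjugates under $G_\Q$ in $W^0_{k,p}$. It therefore suffices to show that, for large $k$, there is no $G_\Q$-stable $W\subset W^0_{k,p}$ with $0<\dim W\le m$.

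Suppose there is. Let $\CD\subset\CD_k$ be the filtered module of $W$, put $S=\CD\cap S_k\subset S_k^0$, and let $Q$ be the characteristic polynomial of $\vp$ on $\CD$. The character $\det W$ is a power of the cyclotomic character up to finite order, and it is pure of weight $w\dim W$. It follows that $\dim\CD=2d$ with $d=\dim S$, and that $|\det(\vp|\CD)|=|p|^{wd}$.

Let $b_+,b_-:S\to\CD/S$ be induced by $\vp$ and by $U=p^w\vp^{-1}$. Jacobi's identity for the minors of an inverse matrix gives
\[
\det b_-=\pm p^{wd}\det(\vp|\CD)^{-1}\det b_+,\qquad\text{so}\qquad|\det b_-|=|\det b_+| .
\]
Put $\delta=1/(10d)$, so that $\delta\gg1/\log k$. We claim that there are $f,f',f''\in S$ with
\begin{equation}\label{pencil}
Uf+\vp f''=f'\ \text{ in }\CH_k,\qquad\|f\|_{1/2}=1,\qquad\|f''\|_{1/2}\le p^{k/10},
\end{equation}
such that either $f'\in\C_pf$ or $\|f''\|_{1/2}\le p^{-\delta k}$.

If $b_-$ has a kernel, take $f$ in it and $f''=0$. Otherwise $\Lambda=-b_+^{-1}b_-$ is an automorphism of $S$ with $|\det\Lambda|=1$, and $U+\vp\Lambda$ maps $S$ to $S$. We take $f''=\Lambda f$, and use operator norms for $\|\cdot\|_{1/2}$. If $\|\Lambda^{-1}\|>p^{\delta k}$, we can choose $f$ with $\|\Lambda f\|_{1/2}\le p^{-\delta k}$. If not, Cramer's rule in an orthonormal basis gives $\|\Lambda\|\le p^{(d-1)\delta k}\le p^{k/10}$, and we choose for $f$ an eigenvector of $U+\vp\Lambda$. This proves the claim.

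By \eqref{pencil} there is $h_0\in\CM^0_{2-k}$ with $\theta^wh_0=Uf+\vp f''-f'$. Put $g=Tf-f'\in\CE_k$. On the annuli,
\begin{equation}\label{h0}
\theta^wh_0=g-\vp\fa f+\vp f'',\qquad\text{so}\qquad h_0\equiv VIf''-\fa VIf .
\end{equation}
Lemma \ref{global} and Proposition \ref{eichler}(a) give $\|h_0\|_0\le\|h_0\|_{1/2}\le\eps p^{k/10}$. Hence, for large $k$,
\begin{equation}\label{gsmall}
\|g\|_0\le\eps p^{k/10}\le p^{-3J}.
\end{equation}

\noindent{\bf Case 1:} $f'=af$. We have $\|f\|_0\ge p^{-J/2}$ by \eqref{growth}, and $Q(\vp)f=0$ in $\CH_k$. So \eqref{gsmall} contradicts Proposition \ref{key}.

\smallskip
\noindent{\bf Case 2:} $\|f''\|_{1/2}\le p^{-\delta k}$. We bound $\|h_0\|_0$ from below and from above. Put $v_\pm=\frac12\pm\delta$. By \eqref{h0}, Lemma \ref{global} and Proposition \ref{eichler}(a),
\[
\|h_0\|_{v_+}\le\eps,\qquad\|VIf''\|_{v_-}\le\eps\|f''\|_{v_+}\le\eps p^{-\delta(k-J)}.
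\]
Proposition \ref{eichler}(b), applied to $\fa^{-1}(VIf''-h_0)\equiv VIf$, gives $\|VIf''-h_0\|_{v_-}\ge\eps p^{-3}k^{-2}$. So $\|h_0\|_{v_-}\ge\eps p^{-3}k^{-2}$ for large $k$. By convexity of $\log\|h_0\|_v$,
\begin{equation}\label{lower}
\log(\|h_0\|_0/\eps)\ge-O(\delta^{-1}\log k)\ge-O(\log^2k).
\end{equation}

Choose $h_Q\in\CM^0_{2-k}$ with $\theta^wh_Q=Q(\vp)f$. Put $h=Vh_Q$ and $h'=-Q(V)h_0$. By \eqref{h0},
\[
\theta^w(\fa h-h')=Q(\vp)(g+\vp f'').
\]
Both $\|g\|_r$ and $\|f''\|_r$ are at most $p^{-\delta J}$. So \eqref{ker} and \eqref{prec2} give
\[
h\equiv VQ(V)If\prec\eps,\qquad\fa h-h'\equiv Q(V)(Ig+VIf'')\prec\eps p^{-\delta J}.
\]
Proposition \ref{rigid} with $\eta=\delta J/2$ and Lemma \ref{iso} now give
\[
\|h_0\|_0=\|h'\|_0\le\eps p^{-\eta v_0/s}.
\]
Since $\eta v_0\gg k^{3/4}/\log k$, this contradicts \eqref{lower}.
\end{proof}

\section{Newforms paired with noncongruence forms}

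The definition of the Atkin--Swinnerton-Dyer relation excludes the primes dividing the level of the newform. To apply Theorem \ref{A} at a fixed prime, we must first control this level.

\begin{proof}[Proof of Theorem \ref{C}]
Let $f\ne0$ and $g$ satisfy the relation outside $M$, in weight $k$. For a good prime $p\nmid MN_g$, put
\[
R_p=Z^2-\chi(p)^{-1}b_pZ+\chi(p)^{-1}p^w .
\]
By Lemma \ref{bounded}, \eqref{Uinv} and Proposition \ref{comp}, we have $P_k(\vp)R_p(\vp)f=0$ in $\CD_k$. If $R_p$ and $H_p$ were coprime, then $f\in\operatorname{Fil}^w$ would lie in the unit root subspace of $\CD_k$, contrary to weak admissibility. So $R_p$ and $H_p$ have a common root.

Let $\ell\in\{2,3\}$. Let $\rho$ be the $\ell$-adic representation of the conjugate newform $\bar g$, normalized so that the geometric Frobenius at $p$ has characteristic polynomial $R_p$. It is irreducible \cite{Rib}, and away from $\ell$ its conductor is $N_g$ \cite{Car}. By Chebotarev's theorem and continuity of the resultant, every element of $G_\Q$ has a common eigenvalue in $\rho$ and in $W_{k,\ell}$.

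Let $\mathcal N\subset G_\Q$ be the kernel of $W_{k,\ell}$. Each element of $\mathcal N$ has the eigenvalue $1$ in $\rho$, so $\operatorname{tr}\rho=1+\det\rho$ on $\mathcal N$. Since $\mathcal N$ is normal, $\rho|_{\mathcal N}$ is semisimple, and hence isomorphic to $1\oplus\det\rho$. Its space of fixed vectors is nonzero and stable under $G_\Q$. So $\rho$ is trivial on $\mathcal N$.

It follows that no good prime divides $N_g$. Fix a good prime $p\nmid M$. Then $f$ satisfies a three-term relation at $p$. If $f$ is not a congruence form, Theorem \ref{A} gives $k<k_0(\G,p)$.

Finally fix $k$. Let $p'$ be a prime dividing $6n_\G$, and choose $\ell\in\{2,3\}$ different from $p'$. The wild inertia group at $p'$ has finite image in $GL(W_{k,\ell})$. So the upper ramification groups beyond some index $u_0\geq0$, independent of $g$, lie in $\mathcal N$. The exponent of $p'$ in $N_g$ is then at most $2(u_0+1)$. Both the weight and the level of $g$ are therefore bounded.
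\end{proof}

\end{document}
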